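\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts, amssymb}
\usepackage{hyperref}
\usepackage{parskip}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\B}{{\mathbf B}}
\newcommand{\rr}{{\mathbf R^2}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\Ec}{{E_{\mathrm{crit}}}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

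\title[Blowup near complex hyperbolic space]{Schr\"odinger Map Blowup Arbitrarily Close to Complex Hyperbolic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Energy-critical Schr\"odinger maps from $\R^{2+1}$ to hyperbolic space are expected to be globally regular at all energies, as wave maps and harmonic map heat flows are. We show that such a statement cannot be stable under perturbation of the target. In every complex dimension $n\ge 5$, the complex hyperbolic metric is a uniform $C^\infty$ limit of K\"ahler metrics, each equal to it outside a compact set, for which some Schwartz initial data blow up in finite time. The same occurs on finite covers of any compact complex hyperbolic manifold of these dimensions.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The harmonic map heat flow and the wave map equation on the plane can become singular only by concentrating a harmonic sphere \cite{St85, StTa10}. Both are therefore globally regular for closed targets of negative curvature, and this property survives small changes of the metric. Tao introduced the caloric gauge \cite{Tao04} to study large wave maps into hyperbolic space. Smith \cite{Sm09} constructed it, with Schr\"odinger maps in view, for all targets of bounded geometry and all energies below the least energy $\Ec$ of a nontrivial harmonic map. Schr\"odinger maps into hyperbolic space, where $\Ec=\infty$, are expected to be globally regular as well. We prove that for complex hyperbolic targets this cannot hold in the robust way that it does for the other two flows: arbitrarily small changes of the metric produce finite-time blowup.

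We recall what is known about two-dimensional Schr\"odinger maps. Local well-posedness is due to Ding--Wang \cite{DiWa01} and McGahagan \cite{Mc07}. Global regularity at small energy was proved by Bejenaru--Ionescu--Kenig--Tataru \cite{BIKT11} for the sphere and by Li \cite{Li23} for compact K\"ahler targets; see also Dodson--Marzuola \cite{DoMa25}. For the large data conjectures see \cite{Sm10, Ta12}, and for conditional results see \cite{Sm10, DoSm15}. Equivariant maps are treated below the threshold for $S^2$ in \cite{BIKT13} and at large energy for $\mathbf H^2$ in \cite{BIKT16}. The blowup solutions of Merle--Rapha\"el--Rodnianski \cite{MRR13} and Perelman \cite{Pe14} concentrate a harmonic sphere. Recently Wei \cite{We26} and Chung--Han \cite{ChHa26} constructed travelling waves into $S^2$ with energy below $4\pi$, of a kind observed numerically by Cooper \cite{Co98}. These do not scatter, but they are global and owe their existence to positive curvature. Wave maps into negatively curved targets can blow up in high, energy-supercritical dimensions; see \cite{DoGl19}.

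A \emph{Schr\"odinger map} into a K\"ahler manifold with complex structure $J$ is a solution of
\begin{equation}\label{SM}
\partial_t\phi=J\,(\phi^*\nabla)_j\partial_j\phi ,\qquad (t,x)\in I\times\rr .
\end{equation}
The energy $E(\phi)=\frac12\int|\partial_x\phi|^2\,dx$ is conserved, and it is invariant under the scaling $\phi(t,x)\mapsto\phi(\lambda^2t,\lambda x)$. Complex hyperbolic space is the unit ball $\B^n\subset\C^n$ with the metric $g_0$ of K\"ahler potential
\[
\Phi_0=-\log(1-|z|^2).
\]
We measure perturbations of the potential uniformly with respect to $g_0$:
\[
\|\psi\|_N:=\sum_{j\le N}\sup_{\B^n}|\nabla^j\psi|_{g_0}.
\]
If $\|\psi\|_4$ is small, then $\Phi_0+\psi$ defines a complete metric with sectional curvatures close to the interval $[-4,-1]$. In particular $\Ec=\infty$.

We first construct a radial time-periodic solution and then make it collapse. The obstacle to the first step is that $\Phi_0$ is geodesically convex, which rules out such solutions (Remark \ref{R:virial}). Our perturbation overcomes this a little at a time. Over long ranges of $y=|x|$ the solution runs along geodesics at a constant speed $y|\partial_y\phi|$, which we call its \emph{flux}. In \S\ref{S:outer} we attach a decaying tail at spatial infinity, with small flux. In \S\ref{S:flux} we find a way to close the solution at the origin when the flux is near $2$, and a way to raise the flux slightly by adding a fast circular oscillation. In \S\ref{S:periodic} we repeat the latter step many times. After each step we straighten the oscillation by a change of chart, so that the same two coordinates can be used again. This keeps the dimension fixed. The collapse is constructed in \S\ref{S:blowup}.

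The strategy of choosing a solution first, solving its conservation laws, and then adjusting the equation is Tao's \cite{Tao18}, who used it for supercritical semilinear systems. The use of successive fast oscillations goes back to Nash \cite{Na54}. Solutions generated by a Killing field are harmonic maps with potential, as in \cite{SSW12}. Lemma \ref{L:bend} exploits a geometric phase in the sense of Berry \cite{Be84}, and the collapse imitates the pseudoconformal solution of the mass-critical Schr\"odinger equation (see \cite{Me93}).

Our results are the following. Let $n\ge5$, $N\ge4$ and $\epsilon>0$.
\begin{itemize}
\item Theorem \ref{T:periodic}: There is $\psi\in C_c^\infty(\B^n)$ with $\|\psi\|_N<\epsilon$ such that the metric with potential $\Phi_0+\psi$ admits a nonconstant time-periodic Schr\"odinger map that is Schwartz in $x$.
\item Theorem \ref{T:main}: There is $\psi\in C_c^\infty(\B^n)$ with $\|\psi\|_N<\epsilon$ such that this metric admits a smooth Schr\"odinger map on $[-T,0)\times\rr$, Schwartz in $x$, with $\|\partial_x\phi(t)\|_{L^\infty}\sim|t|^{-1}$. All of its energy concentrates at the origin as $t\to0$.
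\item Corollary \ref{C:compact}: Every compact complex hyperbolic manifold of dimension $n$ has a finite cover on which the same blowup occurs for a K\"ahler metric that is cohomologous to the hyperbolic one and $\epsilon$-close to it in $C^N$.
\end{itemize}
Thus no pinching condition, and no $C^\infty$-open condition satisfied by $g_0$, implies large data regularity for \eqref{SM}. We do not decide the large data problem for $g_0$ itself, for $\mathbf H^2$, or for $S^2$, and we do not claim that $n=5$ is the least possible dimension.

\section{Notation and basic identities}\label{S:notation}

We fix $N\ge4$ and a sufficiently small $\epsilon>0$, and call $\psi$ \emph{small} if $\|\psi\|_N\le\epsilon$. Constants may depend on $N$. It suffices to prove the theorems with $C\epsilon$ in place of $\epsilon$, where $C$ is independent of $\epsilon$. The norm $\|\psi\|_N$ is comparable to the supremum, over holomorphic isometries $T$, of the Euclidean $C^N$ norm of $\psi\circ T$ near a fixed point. All our bounds on perturbations are read off in this way.

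For a real function $\Phi$ and $\xi,\xi'\in\C^n$ put
\[
g_\Phi(\xi,\xi')=\Re\big(\Phi_{a\bar b}\xi^a\overline{\xi'^b}\big)
=\tfrac14\big(D^2\Phi(\xi,\xi')+D^2\Phi(i\xi,i\xi')\big),\qquad
\alpha_\Phi(\xi)=-\tfrac14d\Phi(i\xi).
\]
Then $d\alpha_\Phi(\xi,\xi')=g_\Phi(i\xi,\xi')$. The \emph{residual} of a map $\phi$ is the covector
\begin{equation}\label{residual}
\cR_\Phi[\phi](\xi)=\Re\Big\{\big(\Phi_{a\bar c}\,(i\partial_t+\Delta)\phi^a+\Phi_{ab\bar c}\,\partial_j\phi^a\partial_j\phi^b\big)\overline{\xi^c}\Big\}.
\end{equation}
If $g_\Phi>0$, this is $g_\Phi(i\partial_t\phi+(\phi^*\nabla)_j\partial_j\phi,\xi)$, so \eqref{SM} says that $\cR_\Phi[\phi]=0$. The bracket in \eqref{residual} is obtained by applying $i\partial_t+\Delta$ to $\Phi_{\bar c}(\phi,\bar\phi)$ with $\bar\phi$ held fixed. \emph{The residual is linear in $\Phi$.} We say that $\psi$ \emph{removes} a covector field $F$ along $\phi$ if $\cR_\psi[\phi]=-F$.

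All maps are radial. We write $y=|x|$, $\tau=-\log y$, and use a prime for $\partial_y$. Let $A$ be a real diagonal matrix, let $\Phi$ be invariant under $e^{itA}$ and under complex conjugation, and let $\phi=e^{itA}U(y)$ with a real \emph{profile} $U$. The residual is then dual to the real vector
\begin{equation}\label{profile}
\nabla_yU'+y^{-1}U'-AU,\qquad\text{where } AU=\operatorname{grad}\mu,\quad \mu(z)=\tfrac14d\Phi(Az).
\end{equation}
This vector is orthogonal to $U'$ exactly when the \emph{tangential equation}
\begin{equation}\label{tangential}
\big(\tfrac12y^2|U'|^2\big)'=y^2\mu(U)'
\end{equation}
holds.

Until the appendix we take $n=5$ and write $\B=\B^5$. We use coordinates $z=(z_0,z_1,z_+,z_-,z_4)$ and the matrices
\[
A=\diag(1,1,k_0,-k_0,0),\qquad B=\diag(1,-1,0,0,0),
\]
where $k_0$ is an odd integer chosen in \S\ref{S:outer}. Let $\cG$ be the group generated by the maps $e^{i\beta B}$ and the swap $z_0\leftrightarrow z_1$. Until \S\ref{S:blowup} all potentials on $\B$ are $\cG$-invariant.

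We call a $2\pi$-periodic map $\phi$ \emph{embedded} if it is injective on $(\R/2\pi\Z)\times\{y>0\}$, if $z_0=z_1\neq0$ on its image, and if $\partial_t\phi$ and $\partial_y\phi$ are independent over $\C$ for $y>0$. In that case $(t,\beta,y)\mapsto e^{i\beta B}\phi(t,y)$ is a totally real immersion, because $B\phi$ is odd under the swap and the other two derivatives are even.

\section{Geometry}\label{S:geometry}

\subsection{Correcting a potential}

Put $e=\partial_y\phi$. If $\psi$, $D\psi$ and $D^2\psi$ vanish along $\phi$, then $D^3\psi(e,\cdot,\cdot)=0$, and \eqref{residual} gives
\begin{equation}\label{cubic0}
\cR_\psi[\phi]=-\tfrac18D^3\psi(ie,ie,\cdot).
\end{equation}
In particular, let $p,q$ be real functions vanishing along $\phi$ with $dq(ie)=0$, and let $\chi$ be any function. Then
\begin{equation}\label{cubic}
\cR_{\chi p^2q}[\phi]=-\tfrac14\chi\,dp(ie)^2\,dq .
\end{equation}

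More generally, let $\Sigma=\Sigma'\times I$, where $I$ is an interval with coordinate $y$, and let $V$ be a vector field on $\Sigma$. For $z:\Sigma\to\B$ define $\cR_\Phi[z]$ by \eqref{residual}, with $Vz$ in place of $\partial_t\phi$ and $\Delta=\partial_y^2+y^{-1}\partial_y$. For a symmetric tensor $\gamma$ and a one-form $\alpha$ on $\Sigma$ set, in product coordinates,
\begin{equation}\label{D}
\cD(\gamma,\alpha)_\mu=d\alpha(V,\partial_\mu)+y^{-1}\partial_y(y\gamma_{y\mu})-\tfrac12\partial_\mu\gamma_{yy}.
\end{equation}
The Leibniz rule and the symmetry of the connection give
\begin{equation}\label{laws}
z^*\cR_\Phi[z]=\cD(z^*g_\Phi,z^*\alpha_\Phi)
\end{equation}
when $g_\Phi>0$, and hence for all $\Phi$ by linearity. These conservation laws are the only constraints on a residual.

\begin{lemma}\label{L:jets}
Let $z$ be a totally real embedding. Let $\gamma$, $\alpha$ and a covector field $F$ along $z$ vanish for $y$ outside a compact subinterval of $I$, and suppose that $z^*F=\cD(\gamma,\alpha)$. Then there is $\psi$, supported in a prescribed thin tube about their support, with $\cR_\psi[z]=F$.

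The function $\psi$ depends linearly and locally on $(\gamma,\alpha,F)$, and $\|\psi\|_N$ is bounded by finitely many of their derivatives. The constant is locally uniform with respect to $z$ and $V$ in the $C^\infty$ topology, for a fixed radius of the tube. Holomorphic isometries preserving the data preserve $\psi$. If $\gamma=0$ and $\alpha=0$, then $\psi$ depends only on the image of $z$, the direction of $e$, and $F/|e|^2$.
\end{lemma}

\begin{proof}
Identify the tube with a disc bundle in the normal bundle, using the exponential map of $g_0$. We take $\psi$ to be a radial cutoff times $\psi_1+\psi_2+\psi_3$, where $\psi_j$ is a homogeneous polynomial of degree $j$ on each fibre. By total reality the map $\xi\mapsto(i\xi)^\perp$ is injective on tangent vectors. We can therefore choose $\psi_1$ with $z^*\alpha_{\psi_1}=\alpha$, and then $\psi_2$ with $z^*g_{\psi_1+\psi_2}=\gamma$. The second choice does not affect the first.

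By \eqref{laws}, $G=F-\cR_{\psi_1+\psi_2}[z]$ annihilates tangent vectors, so it is a linear function on the fibres. Let $p$ be linear on the fibres with $p((ie)^\perp)=1$, and put
\[
\psi_3=-\tfrac43\big(3p^2G-2G(ie)p^3\big).
\]
Then \eqref{cubic0} gives $\cR_{\psi_3}[z]=G$. Making each choice of least norm gives the remaining assertions.
\end{proof}

\begin{corollary}\label{C:glue}
Suppose in addition that $\Sigma'$ is a product of lines and circles, and that $V$ is a constant vector field on $\Sigma'$ whose $\partial_\theta$ component is $1$, where $\theta$ is one of the coordinates. Let $F$ be compactly supported in $y$, let it annihilate $T\Sigma'$, and let $F(e)$ depend only on $y$. Then $F$ is removed by a function $\psi$ whose norm is bounded by finitely many derivatives of $F$.
\end{corollary}

\begin{proof}
Take $\gamma=\gamma_{yy}(y)\,dy^2$ and $\alpha=\alpha_\theta(y)\,d\theta$. The only nonzero component of \eqref{D} is $(2y^2)^{-1}(y^2\gamma_{yy})'-\alpha_\theta'$. Choose $\gamma_{yy}$ to be a multiple of a fixed bump, with $\int\gamma_{yy}\,dy/y=-\int F(e)\,dy$. Then $\cD(\gamma,\alpha)=-z^*F$ has a compactly supported solution $\alpha_\theta$.
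\end{proof}

\subsection{Charts at infinity}

A second model for complex hyperbolic space is
\[
\cS=\{(w,\zeta)\in\C\times\C^4:\ \rho:=\Re w-2|\Im\zeta|^2>0\},\qquad\zeta=(\zeta_0,\zeta_1,\zeta_2,\zeta_3),
\]
with potential $-\log\rho$. Real Euclidean motions of $\zeta$ and the dilations $(w,\zeta)\mapsto(\lambda^2w,\lambda\zeta)$ are isometries. They act transitively on the real form $\cL=\{\Im w=0,\ \Im\zeta=0\}$. Put
\[
\Omega(\kappa,R)=\{\rho<\kappa^2,\ |\Re\zeta_2|+|\Re\zeta_3|<\kappa,\ \Re w+|\Im w|<R\rho\}.
\]

\begin{definition}
A \emph{ribbon} is a real-analytic embedding
\[
\Lambda:(\R/2\pi c_0\Z)\times(\R/2\pi c\Z)\times D\to\partial\B,
\]
where $D\subset\R^2$ is a small disc about $0$, with the following properties. It is Legendrian, that is, $\sum\overline{\Lambda^a}\,d\Lambda^a=0$. It intertwines $\zeta_0\mapsto\zeta_0+c_0\beta$ with $e^{i\beta B}$, and $\zeta_0\mapsto-\zeta_0$ with the swap. Its \emph{core} is the torus $\zeta_2=\zeta_3=0$. It is \emph{$\delta$-flat} if along the core the induced metric $g_\Lambda$ differs from the Euclidean one by less than $\delta$ in operator norm. Its \emph{chart} is the holomorphic map $F_\Lambda(w,\zeta)=e^{-w/2}\Lambda(\zeta)$.
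\end{definition}

\begin{lemma}\label{L:chart}
Fix $R$ and $m$. If $\delta$ is sufficiently small and $\Lambda$ is $\delta$-flat, then for all small $\kappa$ the map $F_\Lambda$ embeds $\Omega(2\kappa,2R)$, taken modulo periods, in $\B$. On this set
\[
\|\Phi_0\circ F_\Lambda+\log\rho\|_m\le C(R,m)\,\delta .
\]
\end{lemma}

\begin{proof}
The cone over $\Lambda$ is Lagrangian, so $F_\Lambda$ is biholomorphic near $\{w=0\}\times\text{core}$. The Legendrian condition gives $|\Lambda(\zeta)|^2=1+2g_\Lambda(\Im\zeta,\Im\zeta)+O(|\Im\zeta|^3)$. Hence, for real $\zeta^0$,
\[
\lambda^{-2}\big(1-|F_\Lambda(\lambda^2w,\zeta^0+\lambda\zeta)|^2\big)=\Re w-2g_\Lambda(\zeta^0)(\Im\zeta,\Im\zeta)+O(\lambda)
\]
in $C^m$ on compact sets. These translations and dilations bring every point of $\Omega(2\kappa,2R)$ into a compact subset of $\cS$ depending only on $R$.
\end{proof}

In particular, norms measured in $\cS$ and in $\B$ are equivalent on such regions. To \emph{install} the chart in a potential $\Phi$ is to replace $\Phi$ by $(1-\chi)\Phi-\chi\log\rho$. Here $\chi=1$ on $\Omega(\kappa,R)$, $\chi$ is supported in $\Omega(2\kappa,2R)$, and $\chi$ is a product of cutoffs in $\rho/\kappa^2$, $\Re\zeta_2/\kappa$, $\Re\zeta_3/\kappa$, $\Re w/\rho$ and $\Im w/\rho$. Its derivatives are bounded independently of $\kappa$.

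Suppose that $\Phi=f(\Re w)+O(|\Im\zeta|^2)$ near a part of $\cL$. This holds for $\Phi_0\circ F_\Lambda$ and for $-\log\rho$. We call a map $\phi=(w(y),\zeta(t))$ into this part of $\cL$ \emph{ruled with flux $a$} if $w$ increases with $y$ and the arclength along the $w$-line is $a\tau+\text{const}$. For the potential $-\log\rho$ this means that $w=Cy^{2a}$.

\begin{lemma}\label{L:ruled}
Let $\phi$ be ruled with flux $a\le2$, and let $\Phi+\log\rho$ be small in $C^2$ and bounded in $C^{N+2}$. Then $\cR_\Phi[\phi]=g_\Phi(i\partial_t\phi,\cdot)$.

Suppose $\partial_t\zeta=V(\zeta)$ for a real vector field $V$ supported in the chart, and let $\vartheta$ be a cutoff in $\log\rho$ with bounded derivatives. Then $\vartheta\,\cR_\Phi[\phi]$ is removed by a function $\psi$ with
\begin{equation}\label{ruledbound}
\|\psi\|_N\lesssim a^{-N-2}\sup_{\operatorname{supp}\vartheta}\ \frac{y^2}{\sqrt\rho}\sum_{j\le N}\rho^{j/2}\|D^jV\|_{L^\infty}.
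\end{equation}
\end{lemma}

\begin{proof}
On $\cL$ we have $\Phi_{w\bar\zeta_l}=\Phi_{ww\bar\zeta_l}=0$, so the $w$-lines are geodesics and the tension field vanishes. Along $\phi$ the residual is therefore $dq$, where $q=\sum\Phi_{\zeta_j\bar\zeta_l}V^j\Im\zeta_l$ with coefficients evaluated at $(\Re w,\Re\zeta)$. By \eqref{cubic} we may take
\[
\psi=4\vartheta\,(w')^{-2}(\Im w)^2\,q\,\chi,
\]
where $w'$ is regarded as a function of $\rho$, and $\chi$ is a cutoff in $\Im w/\rho$ and $|\Im\zeta|^2/\rho$. Since $w'\sim a\rho/y$, the bound follows by rescaling.
\end{proof}

\section{The outer region}\label{S:outer}

In this section we work in the real three-space $\Pi=\{z\in\R^5:z_0=z_1,\ z_4=0\}$, with orthonormal coordinates $(Z,z_+,z_-)$, where $Z=\sqrt2z_1$. The components with positive weight under $A$ decay at spatial infinity, whereas $z_-$ would radiate. So the solution must leave the origin with $z_-=0$. We first bend such a geodesic until it ends on the cone $\langle Az,z\rangle=0$. Let
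\[
\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]

\begin{lemma}\label{L:bend}
There are an odd integer $k_0>1$, an angle $\omega\in(0,\pi/2)$, and a small $\psi\in C_c^\infty(\{3/4<|z|<1\})$ with the following properties. The function $\psi$ is invariant under $\cG$, $e^{itA}$, conjugation, and $z_4\mapsto-z_4$. The geodesic $\gamma\subset\Pi$ of $\Phi_0+\psi$ leaving $0$ with velocity $(\cos\omega,\sin\omega,0)$ tends to a point $z^*\in\partial\B$ with
\[
\langle Az^*,z^*\rangle=0,\qquad Z^*z^*_+z^*_-\ne0 .
\]
Where $|\gamma|\ge1/2$, both $Z$ and $|\gamma|$ have positive derivative, and $\dot\gamma$ is not parallel to $A\gamma$.
\end{lemma}

\begin{proof}
Let $e^{-u}=1-|z_0|^2-|z_1|^2$ and $z'=(z_+,z_-,z_4)$. We take
\[
\psi=\chi(e^u|z'|^2)\,e^u\Big(p_1(u)\big(|z_+|^2-|z_-|^2\big)+2p_2(u)\Re(z_+z_-)\Big),
\]
where $\chi$ is supported in $[0,1/2]$ and equals $1$ near $0$. The automorphism of $\B$ moving $(z_0,z_1,0)$ to the origin shows that $u$ and $e^{u/2}z'$ have bounded derivatives on the support. Thus $\|\psi\|_N\lesssim\|(p_1,p_2)\|_{C^N}$.

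The axis $Z=\tanh s$, $z'=0$ remains a geodesic. Let $\mathbf n=(n_+,n_-)$ be the derivative of $(z_+,z_-)$ along $\gamma$ with respect to $\omega$ at $\omega=0$. Put
\[
D=I+p_1\sigma,\qquad P=D+p_2\sigma_1,\qquad \varkappa=du/ds=2\tanh s .
\]
To first order in $z'$ we have $\Phi_{\bar z_\pm}=e^u(Dz'+p_2\sigma_1\bar z')_\pm$. The geodesic equation says that this has vanishing second derivative with $\bar z$ held fixed, and along the axis the same is true of $e^u$. This gives
\[
(\varkappa e^uD\mathbf n_u)_u+\tfrac14\varkappa e^u(P_{uu}+P_u)\mathbf n=0 ,
\]
and $\mathbf n=(\tanh s,0)$ before the support of $\psi$ is reached.

Let $\mathbf p$ be a smooth path supported in $[0,\infty)$ that runs $m$ times around the square $[0,\epsilon_1]^2$ and then stays at $0$. Take $(p_1,p_2)(u)=\mathbf p(\delta u-1)$. The quantity $\mathbf q=D\mathbf n_u+\frac14P_u\mathbf n$ satisfies
\[
\mathbf q_u+\mathbf q=\big(\tfrac14P_u-\varkappa^{-1}\varkappa_uD\big)\mathbf n_u=O(\delta)\,\mathbf n_u
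\]
for $u\ge1/\delta$, and it is $O(e^{-1/\delta})$ at $u=1/\delta$. By Gronwall's inequality, $\mathbf n=O(1)$ and $\mathbf q=O(\delta^2)$ over the support of $\mathbf p$, which has length $O(1/\delta)$ in $u$. Afterwards $\mathbf n_u=\mathbf q$ decays exponentially. So as $\delta\to0$, the vector $\mathbf n$ converges uniformly to the parallel transport of $(1,0)$ along $\mathbf p$ for the connection
\[
d\mathbf n=-\tfrac14(I+p_1\sigma)^{-1}(\sigma\,dp_1+\sigma_1\,dp_2)\,\mathbf n .
\]
With $D=I+\epsilon_1\sigma$, the holonomy around the square is
\[
e^{\epsilon_1\sigma_1/4}\exp\big(-\tfrac{\epsilon_1}4D^{-3/4}\sigma_1D^{-1/4}\big)=I+\tfrac18\epsilon_1^2\sigma\sigma_1+O(\epsilon_1^3).
\]
The matrix $\sigma\sigma_1$ generates rotations. If $m$ is the integer part of $8\pi/(3\epsilon_1^2)$, then the total holonomy is within $O(\epsilon_1)$ of a rotation by $\pi/3$. Fix $\epsilon_1$ small and then $\delta$ small. Then $\psi$ is small, $|\mathbf n|\sim1$ for $\tanh s\ge1/4$, and $|n_-(\infty)|>|n_+(\infty)|>0$.

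Beyond the support of $\psi$, the geodesics in $\Pi$ are Euclidean straight lines. So the endpoint $z^*$ depends smoothly on $\omega$, and $(z_+^*,z_-^*)=\omega\mathbf n(\infty)+O(\omega^2)$. The ratio $Z^{*2}/(z_-^{*2}-z_+^{*2})$ is continuous and comparable to $\omega^{-2}$ for small $\omega>0$. We choose $\omega$ small so that it is an odd integer $k_0$. Then $\langle Az^*,z^*\rangle=0$. Where $|\gamma|\ge1/2$, the slope of $\dot\gamma$ with respect to the $Z$-axis is $O(\omega)$, while that of $A\gamma$ is at least a constant times $k_0\omega\sim\omega^{-1}$. The last assertion follows.
\end{proof}

Let $\Lambda'$ be an analytic parametrization, isometric at $0$ and with $\Lambda'(0)=z^*$, of the surface
\[
\{z\in\R^5:\ |z|=1,\ \langle Az,z\rangle=\langle Bz,z\rangle=0\}.
\]
With $c_0=|Bz^*|$ and $c=|Az^*|$, define
\begin{equation}\label{firstribbon}
\Lambda(\zeta)=e^{i\zeta_0B/c_0}\,e^{i\zeta_1A/c}\,\Lambda'(\zeta_2,\zeta_3).
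\end{equation}
This is a ribbon, isometric along its core. It is injective because $k_0$ is odd. On its image $\mu=0$.

\begin{proposition}\label{P:outer}
There are $a_0\in(0,1)$, a small $\psi\in C_c^\infty(\B\setminus\{0\})$, and an embedded map $\phi=e^{itA}U(y)$, $y>0$, with the following properties.
\begin{enumerate}
\item For large $y$ the profile $U$ has $z_-=z_4=0$, and $U$ and its derivatives are $O(e^{-3y/4})$.
\item For small $y$ the map is ruled with flux $a_0$ along the curve $\zeta=(0,ct,0,0)$ of the ribbon \eqref{firstribbon}.
\item The residual for $\Phi_0+\psi$ is $\vartheta\,g_0(i\partial_t\phi,\cdot)$. Here $\vartheta$ is a cutoff supported in the ruled part and equal to $1$ near $y=0$, and the right side of \eqref{ruledbound} is at most $\epsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
We start with the potential of Lemma \ref{L:bend}. In $\{|z|\le3/4\}$ the profile equation is
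\begin{equation}\label{balleq}
(yHU_j')'=A_{jj}\,yHU_j,\qquad H=(1-|U|^2)^{-1}.
\end{equation}
For fixed $\tau_0$ and small $a$, Volterra iteration from infinity gives a solution on $y\ge e^{-\tau_0}$ that agrees with
\[
a\big(\cos\omega\,K_0(y),\ \sin\omega\,K_0(\sqrt{k_0}\,y),\ 0\big)
\]
up to a relative error $O(a^2)$ in each component. Here $K_0$ is the modified Bessel function, and $-yK_0'(y)\to1$ as $y\to0$.

We continue this solution inwards. Its equation is $\nabla_\tau U_\tau=e^{-2\tau}AU$. While $|U_\tau|\le2a$ and $U$ stays in a fixed compact set, $|AU|\lesssim a(1+\tau)$. The total forcing on $\tau\ge\tau_0$ is then $O(a\tau_0e^{-2\tau_0})$. Letting $a\to0$ and then $\tau_0\to\infty$, we see that $U$, as a function of $s=a\tau$, converges to $\gamma$ in $C^\infty_{\rm loc}(0,\infty)$.

While $|U|\le3/4$, equation \eqref{balleq} shows that $Z$ and $z_+$ are positive and decreasing in $y$. Their Wronskian shows that $z_+/Z$ is strictly decreasing. Hence
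\[
-\frac{yHz_+'}{k_0z_+}=\frac1{z_+(y)}\int_y^\infty yHz_+\,dy<\frac1{Z(y)}\int_y^\infty yHZ\,dy=-\frac{yHZ'}{Z},
\]
so $U'$ is not parallel to $AU$. Further in, the same conclusion and the monotonicity of $|U|$ follow from Lemma \ref{L:bend}.

The geodesic $\gamma$ is asymptotic to the ray through $z^*$. Fix a large distance $R'$. Between the distances $R'$ and $R'+1$ from the origin, bend the path of $U$ onto this ray. This can be done with geodesic curvature whose derivatives are $O(e^{-R'})+o(1)$ as $a\to0$. Parametrize the new path by solving \eqref{tangential}. Its speed in $\tau$ is $a(1+o(1))$. On the ray, where $\mu=0$, the speed is a constant $a_0$. This gives (2).

The residual is real and annihilates $U'$. After division by $|U'|^2$, it is $O(e^{-R'})+o(1)$ between the distances $R'$ and $R'+2$. The orbit of this piece of the path under $e^{i(tA+\beta B)}$ converges, after rescaling in the chart, to a flat piece of $\cL$ as $R'\to\infty$ and $a\to0$. So the constant in Lemma \ref{L:jets} is uniform. For $R'$ large and then $a$ small, that lemma, with $\gamma=0$ and $\alpha=0$, removes the residual down to the ruled part by a small perturbation. What remains has the form (3), because $y^2/\sqrt\rho\lesssim e^{-\tau}$ and $\tau\gtrsim R'/a$ there. Finally, $\phi$ is injective because $|U|$ is strictly monotone and $\arg z_1=t$.
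\end{proof}

\section{Changing the flux}\label{S:flux}

We now work in $\cS$, in the coordinates
\[
\nu_\pm=\frac{\zeta_2\pm i\zeta_3}{\sqrt2},\qquad v=w+2\nu_+\nu_-,\qquad
\rho=\Re v-|\nu|^2-2(\Im\zeta_0)^2-2(\Im\zeta_1)^2 .
\]
Rotation of the $(\zeta_2,\zeta_3)$-plane acts by $\nu\mapsto e^{it\sigma}\nu$, and $\nu_-=\overline{\nu_+}$ on $\cL$. All perturbations in this section are invariant under this rotation, under real translations of $\zeta_0$ and $\zeta_1$, and under $\zeta_0\mapsto-\zeta_0$. They have compact support modulo these translations.

Consider maps $v=r(y)$, $\nu=e^{it\sigma}\nu(y)$, $\zeta_0=\zeta_1=0$, with real profile $U=(r,\nu)$. Put $\ell=-\frac12\log\rho$. The metric on real profiles is $d\ell^2+\rho^{-1}|d\nu|^2$, and $\mu=\langle\sigma\nu,\nu\rangle/(2\rho)$. If \eqref{tangential} holds and $\rho'\neq0$, then the residual is
\begin{equation}\label{force}
f\cdot\Big(d\nu-\frac{\nu'}{\rho'}\,d\rho\Big),\qquad
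f=\frac1y\Big(\frac{y\nu'}\rho\Big)'-\frac{\sigma\nu}\rho=\frac{\nu_{\tau\tau}+2\ell_\tau\nu_\tau-y^2\sigma\nu}{y^2\rho}.
\end{equation}
Where also $f=0$, we have
\begin{equation}\label{elleq}
\Delta\ell=\frac{|\nu'|^2+\langle\sigma\nu,\nu\rangle}{\rho},\qquad\Big(\frac{yr'}\rho\Big)'=0 .
\end{equation}

Let $a\in[a_0,2]$. At $\nu=0$ there is the solution $\rho=y^{2a}$. The linearized equation for $\nu_+$ has the decaying solution $\cK_a=\text{const}\cdot y^aK_a(y)$, which we normalize by $\cK_a(0)=1$. As $y\to0$, all $\tau$-derivatives of $\cK_a$ tend to $0$. For small $\eta>0$, Volterra iteration from infinity gives an exact solution, the \emph{tail}, with
\begin{equation}\label{tail}
\rho=y^{2a}\big(1+O(\eta^2e^{-y/2})\big),\qquad \nu=\eta\big(\cK_a+O(\eta^2e^{-y/2}),\,0\big).
\end{equation}
These estimates hold with all derivatives, uniformly in $a$, on any fixed interval bounded away from $y=0$.

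We next turn the vector $\nu$. Let $\mathbf n_*$ be $(1,1)$ or $(1,2)$, and let $\epsilon'$ be small in terms of $\epsilon$ and $a_0$. Choose $y_+\le\epsilon'$ small and then $y_-\ll y_+$. On $[y_-,y_+]$ prescribe $\nu$ so that
\begin{itemize}
\item $\nu$ agrees with the tail near $y_+$ and equals $\eta\mathbf n_*$ near $y_-$;
\item $|\nu|\sim\eta$, and the $\tau$-derivatives of $\nu/\eta$ of orders $1,\dots,N+2$ are $O(\epsilon')$;
\item $\nu_+\ge|\nu_-|$ if $\mathbf n_*=(1,1)$.
\end{itemize}
Determine $\rho$ by continuing \eqref{tangential} inwards. For small $\eta$ we get $\rho=y^{2a}(1+O(\eta^2))$ with all derivatives. By \eqref{force}, $y^2\rho f/\eta=O(\epsilon')$ with $N$ derivatives in $\tau$.

\begin{lemma}\label{L:turn}
Suppose that a profile satisfies \eqref{tangential} and these bounds on $\rho$, $\nu$ and $f$ on a fixed interval. Let $\vartheta$ be a cutoff supported in that interval, with bounded $\tau$-derivatives. For small $\eta$, the product of $\vartheta$ and the residual is removed by a small function. This function is supported in the corresponding range of $\rho$ and vanishes to second order along the map.
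\end{lemma}

\begin{proof}
Regard $\nu$, $f$, $r'$ and $\vartheta$ as functions of $\rho$. The symmetric matrix
\[
M=\frac{f\otimes\nu+\nu\otimes f}{|\nu|^2}-\frac{(f\cdot\nu)\,\nu\otimes\nu}{|\nu|^4}
\]
satisfies $M\nu=f$, and $y^2\rho M=O(\epsilon')$ with $N$ derivatives. Define the rotation-invariant functions
\begin{align*}
Q_\rho(\nu)&=\tfrac12M_{++}|\nu_+|^2+\tfrac12M_{--}|\nu_-|^2+M_{+-}\Re(\nu_+\nu_-),\\
q&=Q_\rho(\nu)-Q_\rho(\nu(\rho)).
\end{align*}
Along the map, $q=0$ and $dq$ is the residual \eqref{force}. By \eqref{cubic} we may take $\psi=4\vartheta\,(r')^{-2}(\Im v)^2q\,\chi$, where $\chi$ is a cutoff in $|\nu|^2/\rho$, $\Im v/\rho$ and $|\Im(\zeta_0,\zeta_1)|^2/\rho$. Since $r'\sim a\rho/y$, we have $\|\psi\|_N\lesssim_{a_0}\epsilon'$. The bound does not deteriorate as $\eta\to0$.
\end{proof}

\subsection{Raising the flux}

\begin{proposition}\label{P:raise}
Let $a_1<2$. There is $\iota>0$ such that for every $a\in[a_0,a_1]$ there are a small perturbation and a profile on $(0,\infty)$ with the following properties. The profile has $\rho'>0$ and $r'>0$, and it equals a tail \eqref{tail} for large $y$. For $y\le y_-$ the map is ruled along a circle, with a flux $a^+$ satisfying $a+\iota\le a^+<2$. The residual is a cutoff multiple of $g(i\partial_t\phi,\cdot)$ supported in $y\le y_-$, and Lemma \ref{L:ruled} removes it by a small function.
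\end{proposition}

\begin{proof}
Take $\mathbf n_*=(1,1)$ and keep $\nu=\eta\mathbf n_*$ for all $y\le y_-$. There the map lies in $\cL$ and $\mu=0$, so \eqref{tangential} gives $\rho=Cy^{2a^+}$. Integrating \eqref{tangential} over $(0,\infty)$ gives
\[
(a^+)^2-a^2=4\int_0^\infty\mu\,y\,dy .
\]
We have $\mu\ge0$ everywhere and $\mu\sim\eta^2$ near $y=1$. So $a^+-a\sim\eta^2$, uniformly in $a$, with constants depending on $y_\pm$. Fix $\eta$ small. Lemma \ref{L:turn} removes the residual for $y\ge y_-$ and cuts it off in $[y_-/2,y_-]$.

In Lemma \ref{L:ruled}, take $V$ to be the rotation field cut off at the radius $\rho(y_-)^{1/2}$, which exceeds that of the circle. The right side of \eqref{ruledbound} is then at most $C(a_0)\,y_-^2\sup_{y\le y_-}(y/y_-)^{2-a^+}\le C(a_0)y_-^2$.
\end{proof}

\subsection{The core}

\begin{proposition}\label{P:core}
There is $a_1<2$ such that for every $a\in[a_1,2]$ there are a small perturbation and an exact solution that is smooth on all of $\rr$ and equals a tail \eqref{tail} for large $y$. It has $\rho'>0$ for $y>0$ and $\rho''(0)>0$. The perturbation vanishes near the orbit of $U(0)$.
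\end{proposition}

\begin{proof}
Take $\mathbf n_*=(1,2)$. Continue the profile to $y\le y_-$ by solving \eqref{tangential} together with
\[
(y\nu'/\rho)'=\vartheta\,y\,\sigma\nu/\rho ,
\]
where $\vartheta\ge0$ vanishes near $y_-$ and equals $1$ for $y\le y_-/2$. Lemma \ref{L:turn} removes the whole residual, which is supported in $[y_-/2,y_+]$. Note that $\nu_+'<0$ for $y\le y_-/2$, as long as $\nu_+>0$. We study the limit $(\eta,a)\to(0,2)$.

\emph{Step 1: the limiting profile.} Put $M=-y^2\langle\sigma\nu,\nu\rangle/\rho$. At $y=y_-/2$ we have $M\sim\eta^2$ and $\ell_\tau=2+o(1)$. Suppose that on some further interval
\[
|\nu/\eta-\mathbf n_*|\le\tfrac1{10},\qquad \tfrac32\le\ell_\tau\le3,\qquad M\le\tfrac{16}{25}.
\]
Then $y^2/\rho$ grows in $\tau$ at an exponential rate of at least $1$. Integrating the equation for $\nu$ gives $|\nu_\tau|\le C\eta y^2$ with an absolute constant $C$. Hence $\nu/\eta=\mathbf n_*+O(y_-^2)$, and \eqref{elleq} gives
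\[
\ell_{\tau\tau}=-M\big(1+O(y^2)\big),\qquad M_\tau=M\big(2\ell_\tau-2+O(y^2)\big).
\]
The derivative of $(\ell_\tau-1)^2+M$ is therefore $O(My^2)$. Its integral tends to $0$, since $M$ grows exponentially, at a bounded rate, from the size $\eta^2$. Thus
\[
(\ell_\tau-1)^2+M=1+o(1).
\]
This closes the bootstrap. The profile reaches $M=16/25$ at a radius $y_b\to0$, where $\ell_\tau\to8/5$ and $|\nu_\tau|/\sqrt\rho\to0$.

Put $y_*=y_b/2$, $\rho_*=\rho(y_b)/25$ and $\nu_*=\nu(y_b)$. Rescale by $y=y_*\hat y$ and by the isometry
\[
\nu=\nu_*+\sqrt{\rho_*}\,\hat\nu,\qquad v=|\nu_*|^2+2\sqrt{\rho_*}\,\nu_*\cdot\hat\nu+\rho_*\hat v ,
\]
under which $\hat\rho=\rho/\rho_*$. Since $|\nu_{*\pm}|^2/\rho_*\sim y_*^{-2}\to\infty$, the vector field $y_*^2\,\sigma\nu\cdot\partial_\nu$ in the rescaled profile equation converges to $8\partial_{\hat v}$. The limiting equation has the regular solution
\begin{equation}\label{liouville}
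\hat\nu=0,\qquad\hat\rho=(1+\hat y^2)^2 .
\end{equation}
The Cauchy data of our profile at $\hat y=2$ converge to those of \eqref{liouville}.

\emph{Step 2: closing up.} Fix nonnegative, nonzero bumps $h_0,h_+$ supported in $(2,3)$ and $h_-$ supported in $(4,5)$. Add to the potential
\begin{equation}\label{controls}
\chi\cdot\Big(t_0h_0(\hat\rho)+\sum_\pm t_\pm h_\pm(\hat\rho)\,\frac{|\nu_\pm|-\nu_{*\pm}}{\sqrt{\rho_*}}\Big).
\end{equation}
Here $\chi$ is a cutoff in $(|\nu_\pm|-\nu_{*\pm})/\sqrt{\rho_*}$, $|\Im(\zeta_0,\zeta_1)|^2/\rho_*$ and $\Im v/|\nu_*|^2$, equal to $1$ where these are small. The norm of \eqref{controls} is $O(|t_0|+|t_+|+|t_-|)$ uniformly, and it does not affect the profile on $\hat y\ge2$. In the limit the last factor becomes $\Re\hat\nu_\pm$.

Consider the map sending the central value $U(0)\in\R^3$ and the parameters $(t_0,t_+,t_-)$ to the Cauchy data at $\hat y=2$ of the regular solution. It converges in $C^1$ to the corresponding map for the limiting equation. We claim that the latter has invertible derivative at \eqref{liouville}. The inverse function theorem then produces a regular solution matching our profile, with $(t_0,t_+,t_-)\to0$. That solution converges in $C^2$ to \eqref{liouville}, which gives the assertions about $\rho$.

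We drop the hats. The linearized equations decouple, and along \eqref{liouville} we have $y\rho'=4(\rho-\sqrt\rho)$. By \eqref{residual}, the variation $n$ of $\nu_\pm$ satisfies
\[
(yn'/\rho)'=-\tfrac18t_\pm\,y\rho'^2\big(h_{\rho\rho}+2h_\rho/\rho\big),\qquad h=h_\pm .
\]
Changing the central value adds a constant to $n$. Integration by parts gives
\[
\frac{yn'}\rho\Big|_{y=2}=\frac38\,t_\pm\int h_\pm\,\rho^{-3/2}\,d\rho .
\]
For a potential depending only on $\rho$, the equation at $\nu=0$ is $\Delta\rho-8+\frac12(\log\Phi_{\rho\rho})_\rho\,\rho'^2=0$. So the variation $m$ of $\log\rho$ satisfies
\[
\Delta m+8m/\rho=-\tfrac12t_0\,(\rho^2h_{\rho\rho})_\rho\,\rho'^2/\rho,\qquad h=h_0 .
\]
Changing the central value adds a multiple of $m_0=2\rho^{-1/2}-1$. Since $m_0\,y\rho'/\rho=4(-1+3\rho^{-1/2}-2\rho^{-1})$, we find
\[
y(m'm_0-mm_0')\big|_{y=2}=\frac34\,t_0\int h_0\,\rho^{-3/2}\,d\rho .
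\]
All three integrals are positive, which proves the claim.
\end{proof}

By \eqref{elleq}, the solution just constructed has $r'>0$ for $y\ge y_b$.

\subsection{Adding a drift}

Take one of the profiles above and replace $\zeta_1=0$ by $\zeta_1=ct$. Outside the support of \eqref{controls}, this adds to the residual the term
\begin{equation}\label{drift}
c\,\rho^{-1}\,d\Im\zeta_1 .
\end{equation}
Where $r'>0$, formula \eqref{cubic} shows that a cutoff multiple of \eqref{drift} is removed by
\begin{equation}\label{driftfix}
4c\,\vartheta\,(r')^{-2}\rho^{-1}(\Im v)^2\,\Im\zeta_1\;\chi ,
\end{equation}
where $\chi$ is an invariant cutoff to a neighbourhood of the profile. For a fixed profile, and $\vartheta$ supported away from $y=0$, the norm of \eqref{driftfix} is $O(c\sup y^{2-a})$, with the supremum taken over $\operatorname{supp}\vartheta$. When $c>0$, the vectors $\partial_t\phi$ and $\partial_y\phi$ are independent over $\C$, because only the first has a $\zeta_1$ component. Near the origin of the core we need a different argument.

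\begin{lemma}\label{L:drift}
Fix a solution from Proposition \ref{P:core}. For small $c>0$ there are a further perturbation of size $O(c)$ and a smooth map with $\Re\zeta_1=ct$ that has the following properties. It has the original profile, and $\Im\zeta_1=0$, for $y\ge2y_b$. Its residual is a cutoff multiple of \eqref{drift} supported in $y>y_b$. For $y>0$ we have $\rho'>0$, and $\partial_t\phi$, $\partial_y\phi$ are independent over $\C$.
\end{lemma}

\begin{proof}
Let $\zeta_1=ct+i\xi(y)$, and solve the profile equation for $(r,\nu,\xi)$ on $[0,2y_b]$ with the same central value as before and $\xi(0)=0$. The solution differs from the original by $O(c)$ in $C^\infty$. Interpolate between the two in $[y_b,2y_b]$. Apart from a cutoff multiple of \eqref{drift}, supported where the profile is the original one, the residual is $O(c)$ and supported in this interval.

Apply Corollary \ref{C:glue} to the orbit of this piece of the profile under the rotation and the real translations of $\zeta_0,\zeta_1$. This orbit is totally real, uniformly in $c$, because $r'>0$. The residual annihilates the three group directions, since the profile is real. The corollary removes it.

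It remains to check independence on $(0,y_b]$. If it fails at some $y$, then
\[
(r',\nu',\xi')=\lambda\,(0,\sigma\nu,-c)
\]
for a real $\lambda$. Near the profile the potential is a function of $\rho$, $|\nu_+|$, $|\nu_-|$. Put $H=-\partial_\rho\Phi>0$. Combining the $\bar v$ component of \eqref{residual} with the others gives
\[
(yH\xi')'=-c\,yH,\qquad (yH\nu_\pm')'=\pm yH\nu_\pm ,
\]
the equation for $\nu_\pm$ being valid off the support of $h_\pm$. The first equation gives $\lambda=(yH)^{-1}\int_0^yyH\,dy>0$.

If $\rho/\rho_*<4$, then $\nu_-$ is positive and strictly decreasing on $[0,y]$. Its equation gives $\lambda=(yH\nu_-)^{-1}\int_0^yyH\nu_-\,dy$, which is strictly larger. This is a contradiction.

If $\rho/\rho_*\ge7/2$, then $\nu_+'<0$. Indeed, for $c=0$ this holds at $y_b$, and $yH\nu_+'$ is increasing in $y$ in this range. The inequality persists for small $c$. Hence $\lambda=\nu_+'/\nu_+<0$, again a contradiction.
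\end{proof}

\section{Periodic solutions}\label{S:periodic}

\begin{thm}\label{T:periodic}
For every $N\ge4$ and $\epsilon>0$ there is a $\cG$-invariant $\psi\in C_c^\infty(\B)$ with $\|\psi\|_N<\epsilon$ such that $\Phi=\Phi_0+\psi$ admits a smooth radial $2\pi$-periodic embedded Schr\"odinger map $\phi_*$ on $\R\times\rr$. Moreover:
\begin{enumerate}
\item For large $y$, $\phi_*=e^{itA}U(y)$ with $U$ as in Proposition \ref{P:outer}(1), and $\Phi=\Phi_0$ near $0$.
\item Near the curve $\phi_*(\cdot,0)$ there is a chart in which $\Phi=-\log\rho$. For small $y$ the map $\phi_*$ is, in this chart, the orbit of a profile under a one-parameter group of affine isometries commuting with $\cG$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $a_0$ from Proposition \ref{P:outer} and $a_1$ from Proposition \ref{P:core}. Proposition \ref{P:raise} gives a finite chain of fluxes
\[
a_0=a^{(0)}<a^{(1)}<\dots<a^{(J)},\qquad a_1\le a^{(J)}<2 .
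\]
Fix the $J$ profiles that realize these steps, and a core with flux $a^{(J)}$. Choose $R$ so that these profiles and their perturbations lie in $\{\Re w+|\Im w|<R\rho/2\}$. By Lemma \ref{L:chart}, we may then choose $\delta$ so that installing $J+1$ successive $\delta$-flat charts changes the potential by a small function.

We construct inductively a potential $\Phi$, an embedded map $\phi$ on $\{y>0\}$, and a $\delta$-flat ribbon with the following property, where $a=a^{(j)}$.

\begin{itemize}
\item[$(H_j)$] For $y\le2y_0$ the map is $(w,\zeta)=(Cy^{2a},(0,ct,0,0))$ in the chart. Its residual is \eqref{drift} times a cutoff that vanishes for $y\ge2y_0$ and equals $1$ for $y\le y_0$. The potential equals $-\log\rho$ on a set $\Omega(\kappa,R)$ containing $\phi(\{y\le y_0/2\})$.
\end{itemize}
The construction will allow $y_0$ to be taken as small as we please.

\emph{The first chart.} Start from Proposition \ref{P:outer} and install the chart of \eqref{firstribbon} close to $\partial\B$. Near the ruled part the potential still has the form $f(\Re w)+O(|\Im\zeta|^2)$. Reparametrize the ray by its new arclength, keeping the flux $a_0$. Use Lemma \ref{L:ruled} to remove the residual down to a radius $y_0$ well inside the installed region, and then decrease $\kappa$ so that this last correction vanishes on $\Omega(\kappa,R)$. This gives $(H_0)$.

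\emph{Inserting a profile.} Assume $(H_j)$, and let $k$ be a large integer. Take the profile with outer flux $a=a^{(j)}$ and rescale it by
\[
(t,y)\mapsto(kt,\sqrt k\,y)
\]
and by the dilation with $\lambda^2=Ck^{-a}$. By \eqref{tail}, on $[y_0/4,y_0/2]$ it differs from $\rho=Cy^{2a}$, $\nu=0$ by $O(k^{-\infty})$ with all derivatives. Set $\zeta_1=ct$. In the variables of \S\ref{S:flux} this is a drift with speed
\[
c_k=c\,C^{-1/2}k^{a/2-1},
\]
which tends to $0$ because $a<2$. If $j=J$, we use Lemma \ref{L:drift} to add the drift.

Interpolate between the old map and the rescaled one in $[y_0/4,y_0/2]$, and add the rescaled perturbation to $\Phi$. For large $k$, all of this takes place in $\Omega(\kappa,R)$. The interpolation creates a real residual of size $O(k^{-\infty})$. The $\cG$-orbit of the map over this interval converges in $C^\infty$ to a fixed piece of $\cL$. So Corollary \ref{C:glue} removes this residual by a function that tends to $0$ as $k\to\infty$.

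Next use \eqref{driftfix} to remove the term \eqref{drift}, from $2y_0$ down to the ruled end of the inserted profile, or entirely if $j=J$. This correction has norm $O(y_0^{2-a})$ uniformly in $k$. It is small if $y_0$ was chosen small enough.

The new map is $2\pi$-periodic and embedded. In the chart, $\Re\zeta_1=ct$ determines $t$, and $\rho$ is strictly monotone in $y$. The part of the map that precedes the ruled end is disjoint from this part when $y_0$ is small. Independence of $\partial_t\phi$ and $\partial_y\phi$ was checked in \S\ref{S:flux}. Each correction is localized to its own range of $\rho$, so it does not disturb the rest of the map.

\emph{The next chart.} Suppose $j<J$. For small $y$ the new map is ruled, with flux $a^{(j+1)}$, along a helix
\[
\mathbf h(t)=(ct,\ \varrho\cos kt,\ \varrho\sin kt)
\]
in the variables $(\zeta_1,\zeta_2,\zeta_3)$. Its radius $\varrho$ tends to $0$ as $k\to\infty$. Let $\tilde c$ be its speed and $\mathbf e_2,\mathbf e_3$ its normal and binormal. Define
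\[
\tilde\Lambda(\zeta)=\Lambda\big(\zeta_0,\ (\mathbf h+\zeta_2\mathbf e_2+\zeta_3\mathbf e_3)(\zeta_1/\tilde c)\big).
\]
This is a ribbon. The change of variables is isometric along the helix, and the helix is close to the old core. So $\tilde\Lambda$ is $\delta$-flat when $k$ is large. The two charts have the same coordinate $w$ and the same real form.

Install the new chart close to $\partial\B$. Near the ruled part the potential is $-\log\Re w+O(|\Im\zeta|^2)$ before and after this, so the map remains ruled with the same flux. Apply Lemma \ref{L:ruled} in the old chart, with $V$ the generator of the screw motion, to remove the residual down to a new radius $y_0$. As in the proof of Proposition \ref{P:raise}, the correction has norm $O(y_-^2+c_k)$ however small the new $y_0$ is, because $a^{(j+1)}<2$. Decreasing $\kappa$ as before gives $(H_{j+1})$.

\emph{Conclusion.} After the core is inserted, the residual vanishes and the map is smooth at $x=0$. The installations together are small. Each of the other corrections is small, and any point lies in the supports of boundedly many of them, since those of different stages lie at different distances from the origin. Thus $\|\Phi-\Phi_0\|_N\lesssim\epsilon$. The image of the map is precompact, so we may multiply $\Phi-\Phi_0$ by a cutoff in $\Phi_0$ to make it compactly supported. Properties (1) and (2) hold by construction.
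\end{proof}

\section{Finite-time blowup}\label{S:blowup}

Let $\Phi$ and $\phi_*$ be as in Theorem \ref{T:periodic}. For $t<0$ put $s=-1/t$ and replace $x$ by $sx$. Equation \eqref{SM} becomes
\begin{equation}\label{rescaled}
i\big(\partial_s+s^{-1}y\partial_y\big)\phi+(\phi^*\nabla)_j\partial_j\phi=0 .
\end{equation}
The map $\phi_*(s,y)$ solves this up to an error $O(1/s)$. To absorb the error in the metric, we record the value of $s$ in the target. We use the approximate solution $e^{i\beta B}\phi_*$ with
\[
\beta=1/\log s .
\]
The error is then a flat function of $\beta$, that is, it vanishes to infinite order at $\beta=0$. Lemma \ref{L:jets} does not apply at $y=0$ or as $y\to\infty$, so we first solve the equation exactly there.

\subsection{Exact solutions at the two ends}

At either end write $\phi_*=T_sU$, where $T_s$ is the one-parameter group of Theorem \ref{T:periodic}. Near $y=0$ we use the coordinates of the chart.

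\begin{lemma}\label{L:ends}
There are $0<y_1<y_2$, a time $s_0$, and a smooth radial function $W$, defined for $s\ge s_0$ on $\{y\le y_1\}\cup\{y\ge y_2\}$, such that $e^{i\beta B}T_sW$ solves \eqref{rescaled} and
\begin{equation}\label{symbol}
|\partial_s^j\partial_x^m(W-U)|\lesssim_{j,m}s^{-1-j}e^{-y/4}\qquad\text{for all }j,m .
\end{equation}
\end{lemma}

\begin{proof}
We work with functions holomorphic in the half-plane $\Re s>s_1$, and replace $\overline W$ by its holomorphic counterpart $W^*(s)=\overline{W(\bar s)}$. Let $L$ be a diagonal matrix with $L\ge1$. For bounded holomorphic $G$, the function
\begin{equation}\label{wick}
\mathcal T_LG(s)=-\int_0^\infty e^{u(\Delta-L)}G(s+iu)\,du
\end{equation}
is holomorphic and solves $(i\partial_s+\Delta-L)\mathcal T_LG=G$. This follows by integration by parts, since $i\partial_sG(s+iu)=\partial_uG(s+iu)$.

\emph{The outer end.} We keep $z_-=z_4=0$, so that $A\ge1$ on the remaining components. Put $W=e^{-iy^2/4s}Y$ and $D=\partial_x-ix/2s$. The equation becomes
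\[
(i\partial_s+\Delta-A)Y=\Big(\frac is+\beta_sB\Big)Y-\frac{2\,(Y^*\cdot D_jY)\,D_jY}{1-Y^*\cdot Y}.
\]
For $Y=U+X$, write it as $(i\partial_s+\Delta-A)X=\mathcal N(X)$. Let $\chi$ be a cutoff equal to $1$ for $y\ge y_2$ and supported in $y\ge y_2-1$. We solve $X=\mathcal T_A(\chi\mathcal N(X))$ in the norm
\[
\sup_{\Re s>s_1}\ (\Re s)\,\big\|e^{y/2}(X,\partial_xX)\big\|_{L^\infty_x}.
\]
On $L^\infty$ with the weight $e^{y/2}$, the operators $e^{u\Delta}$ and $\sqrt u\,\partial_xe^{u\Delta}$ have norm $O(e^{u/2})$. So $\mathcal T_A$ is bounded from the corresponding space without derivatives into this one. The source $\chi\mathcal N(0)$ is bounded there, since $|\beta_s|\le1/|s|$. On bounded sets, the Lipschitz constant of $\chi\mathcal N$ tends to $0$ as $y_2,s_1\to\infty$. The contraction principle applies.

\emph{The inner end.} In the chart, $T_s$ and $e^{i\beta B}$ are affine, and the Christoffel symbols are rational functions of $(W,\overline W)$. So for $W=U+X$ the equation has the form $(i\partial_s+\Delta-1)X=\mathcal N(X)$. Here $\mathcal N$ is holomorphic in $(s,X,X^*,\partial_xX)$, and $\mathcal N(0)=O(1/|s|)$. Its Lipschitz constant near $X=0$ is bounded uniformly for small $y$.

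Let $\chi$ equal $1$ for $y\le y_1$ and be supported in $y\le2y_1$. The kernel $\int_0^\infty e^{-u}|\partial_xp_u|\,du$, with $p_u$ the heat kernel, is $O(1/|x|)$. So $G\mapsto\mathcal T_1(\chi G)$ has norm $O(y_1)$ from $L^\infty_x$ to $C^1_x$. For $y_1$ small and $s_1$ large, $X=\mathcal T_1(\chi\mathcal N(X))$ is solved by contraction in the norm $\sup(\Re s)\|X\|_{C^1_x}$.

In both cases the fixed point is radial, and for real $s$ it solves the original equation where $\chi=1$. Cauchy's estimates give the bounds on $s$-derivatives for $s\ge2s_1$. Interior elliptic regularity then gives those on $x$-derivatives.
\end{proof}

\subsection{The conservation laws}

Regard $\theta\in\R/2\pi\Z$, $\beta$ and $y$ as independent variables. For $\beta>0$ put $s=e^{1/\beta}$, $b=1/s$ and $\varsigma=-\beta^2b$. For $\beta\le0$ put $b=\varsigma=0$. The vector field
\[
V=\partial_\theta+\varsigma\,\partial_\beta+b\,y\partial_y
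\]
is smooth. Along the curve $\theta=s$, $\beta=1/\log s$, it is the operator $\partial_s+s^{-1}y\partial_y$ of \eqref{rescaled}.

For small $|\beta|$ define $z(\theta,\beta,y)=e^{i\beta B}\phi_*(\theta,y)$ if $\beta\le0$ or $y_1\le y\le y_2$. For $\beta>0$ define $z=e^{i\beta B}T_\theta W(s,y)$ when $y\le y_1/2$ or $y\ge2y_2$, and interpolate between $W$ and $U$ in the two remaining intervals. By \eqref{symbol}, $z$ is smooth, and $z-e^{i\beta B}\phi_*$ is flat at $\beta=0$ and decays exponentially in $y$. The residual $F=\cR_\Phi[z]$ is supported in $y_1/2\le y\le2y_2$. It is flat at $\beta=0$ and vanishes for $\beta\le0$.

\begin{lemma}\label{L:laws}
There are $\gamma$ and $\alpha$, supported in $y_1/2\le y\le2y_2$, flat at $\beta=0$ and vanishing for $\beta\le0$, with $\cD(\gamma,\alpha)=-z^*F$.
\end{lemma}

\begin{proof}
To any pair $(\gamma,\alpha)$ attach four functions of $(\theta,\beta)$:
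\[
Q=\int_0^\infty\!\alpha_\theta\,y\,dy,\quad M=\int_0^\infty\!\alpha_\beta\,y\,dy,\quad P=\int_0^\infty\!\alpha_y\,y^2\,dy,\quad \mathcal E=\frac12\int_0^\infty\!\gamma_{yy}\,y\,dy .
\]
For pairs that are regular at $y=0$ and decay at infinity, integration of \eqref{D} gives
\begin{align}
\int_0^\infty\cD_y\,y^2\,dy&=(\partial_\theta+\varsigma\partial_\beta)P+2Q+2\varsigma M,\label{m1}\\
\int_0^\infty\cD_\theta\,y\,dy&=\varsigma\partial_\beta Q-2bQ-\partial_\theta(\varsigma M+bP+\mathcal E),\label{m2}\\
\int_0^\infty\cD_\beta\,y\,dy&=\partial_\theta M-2bM-\partial_\beta(Q+\mathcal E)-b\,\partial_\beta P.\label{m3}
\end{align}
Let $(\gamma^0,\alpha^0)=(z^*g_\Phi,z^*\alpha_\Phi)$, so that $\cD(\gamma^0,\alpha^0)=z^*F$. For $\beta\le0$ its four functions do not depend on $\beta$; call them $Q_*,M_*,P_*,\mathcal E_*$. Invariance under the swap gives $d\Phi(B\phi_*)=0$, so $M_*=0$. By \eqref{m1} and \eqref{m2},
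\begin{equation}\label{virial}
Q_*=-\tfrac12\partial_\theta P_*,\qquad \mathcal E_*\ \text{is constant}.
\end{equation}
For $\beta>0$ the four functions differ from these by flat functions.

We now choose $(\gamma,\alpha)$, referring to $(\gamma^0+\gamma,\alpha^0+\alpha)$ as the total pair. Take $\alpha_\beta$ and $\alpha_y$ to be multiples of a fixed bump in $y$, so that the total pair has $M=0$ and $P=P_*$. The $y$ component of the equation to be solved is
\[
V\alpha_y+b\alpha_y-\partial_y\big(\alpha_\theta+\varsigma\alpha_\beta+by\alpha_y\big)+\frac{\partial_y(y^2\gamma_{yy})}{2y^2}=-F(\partial_yz).
\]
It has a compactly supported solution $\alpha_\theta$ exactly when $\int\gamma_{yy}\,dy/y$ takes one prescribed value. Choose $\gamma_{yy}$ as a combination of two fixed bumps that satisfies this condition and also makes the total $\mathcal E$ equal to $\mathcal E_*$. Then solve for $\alpha_\theta$.

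The total pair now has $\cD_y=0$, so \eqref{m1} and \eqref{virial} show that its $Q$ equals $Q_*$. Substituting $(Q_*,0,P_*,\mathcal E_*)$ into \eqref{m2} and \eqref{m3} gives zero, by \eqref{virial}. These are precisely the conditions under which the two remaining equations can be integrated to give compactly supported $\gamma_{y\theta}$ and $\gamma_{y\beta}$. Neither of these enters $\cD_y$. Set the other components of $\gamma$ equal to zero. Every step preserves flatness at $\beta=0$ and vanishing for $\beta\le0$.
\end{proof}

\begin{thm}\label{T:main}
Let $n\ge5$, $N\ge4$ and $\epsilon>0$. There is $\psi\in C_c^\infty(\B^n)$ with $\|\psi\|_N<\epsilon$ such that the K\"ahler metric with potential $\Phi_0+\psi$ admits a smooth radial Schr\"odinger map $\phi:[-T,0)\times\rr\to\B^n$ with the following properties. Its image is precompact, and $\phi(t)$ is Schwartz for each $t$. For a nonconstant time-periodic Schr\"odinger map $\phi_*$,
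\[
\phi(t,|t|\,\cdot)-\phi_*(-1/t,\cdot)\longrightarrow0\qquad\text{as }t\to0^-
\]
in the Schwartz topology. In particular,
\[
\|\partial_x\phi(t)\|_{L^\infty}\sim|t|^{-1},\qquad \tfrac12|\partial_x\phi(t)|^2\,dx\rightharpoonup E(\phi_*)\,\delta_0 .
\]
\end{thm}

\begin{proof}
Let $n=5$; the other cases are treated in Appendix \ref{A}. Since $\phi_*$ is embedded, $z$ is a totally real embedding on $\{y_1/4\le y\le4y_2,\ |\beta|\le\beta_1\}$ for small $\beta_1$. After decreasing $\beta_1$, the image of the remaining values of $y$ avoids a fixed thin tube about the part $y_1/2\le y\le2y_2$.

Lemmas \ref{L:laws} and \ref{L:jets} give a function $\psi_1$ in this tube with $\cR_{\psi_1}[z]=-F$. Extend $\beta$ to the tube by projection. By linearity and locality, $\psi_1$ vanishes for $\beta\le0$ and is flat at $\beta=0$. Multiply $\psi_1$ by a cutoff that equals $1$ for $\beta\le\beta_0$ and vanishes for $\beta\ge2\beta_0$. By flatness, the norm of the product tends to $0$ as $\beta_0\to0$. Add it to $\Phi$.

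For the new potential, the residual of $z$ vanishes when $\beta<\beta_0$. Hence
\[
\phi(t,x)=z\big(s,\ 1/\log s,\ s|x|\big),\qquad s=-1/t,
\]
solves \eqref{SM} for small $|t|$. The map $\phi_*=z(\cdot,0,\cdot)$ is still a solution. The remaining assertions follow from \eqref{symbol}.
\end{proof}

\begin{remark}\label{R:virial}
For $\Phi_0$ itself there is no nonconstant radial time-periodic Schwartz solution. Indeed \eqref{SM} gives
\[
\int_\rr\alpha_\Phi(\partial_t\phi)\,dx=-\frac14\int_\rr\nabla^2\Phi(\partial_j\phi,\partial_j\phi)\,dx .
\]
By \eqref{m1} the left side has mean zero in time. But $\Phi_0=2\log\cosh\operatorname{dist}(0,\cdot)$ is strictly convex. Its convexity degenerates at infinity, and this is what leaves room for Theorem \ref{T:periodic}.
\end{remark}

\appendix

\section{Higher dimensions and compact targets}\label{A}

Let $n>5$ and write points of $\B^n$ as $(z,z'')$ with $z\in\C^5$. Given $\psi$ on $\B^5$, put
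\[
\tilde\psi(z,z'')=\psi(z)\,\chi\big(|z''|^2/(1-|z|^2)\big),
\]
where $\chi$ is supported in $[0,1/2]$ and equals $1$ near $0$. As in Lemma \ref{L:bend}, $\|\tilde\psi\|_N\lesssim\|\psi\|_N$. The ball $\B^5$ is the fixed set of the holomorphic isometry $z''\mapsto-z''$, so it is a totally geodesic complex submanifold. Schr\"odinger maps into it are therefore Schr\"odinger maps into $\B^n$. This extends Theorems \ref{T:periodic} and \ref{T:main} to all $n\ge5$.

\begin{corollary}\label{C:compact}
Let $\mathcal M=\B^n/\Gamma$ be a compact complex hyperbolic manifold with $n\ge5$, and let $N\ge2$ and $\epsilon>0$. Some finite cover of $\mathcal M$ carries a K\"ahler metric, cohomologous to the hyperbolic one and within $\epsilon$ of it in $C^N$, for which a Schr\"odinger map with Schwartz initial data blows up in finite time.
\end{corollary}

\begin{proof}
Apply Theorem \ref{T:main} with $N+2$ in place of $N$ and a smaller $\epsilon$. Let $K$ be a compact set containing the support of $\psi$ and the image of $\phi$. Only finitely many $\gamma\in\Gamma\setminus\{1\}$ satisfy $\gamma K\cap K\neq\emptyset$. A finitely generated linear group is residually finite, so some subgroup $\Gamma'$ of finite index contains none of them. The function $\sum_{\gamma\in\Gamma'}\psi\circ\gamma$ descends to $\B^n/\Gamma'$, and it gives the required metric. The map $\phi$ descends to a Schr\"odinger map. By uniqueness \cite{Mc07}, it is the solution with its initial data.
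\end{proof}

Such manifolds $\mathcal M$ exist in every dimension \cite{Bo63}. For small $\epsilon$ the metrics of Corollary \ref{C:compact} are negatively curved. Their wave maps are then globally regular at all energies \cite{StTa10}, and by \cite{Sm09} every time slice of the blowup solution has a caloric gauge, with bounds independent of the time.

\end{document}
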